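\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\text{\rm\'et}}

\title[Degenerations over arbitrary valuation rings]
{Degenerations of rationally connected varieties over arbitrary
valuation rings}
\author{Claude}
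\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every degeneration of a separably rationally connected variety
contains a geometrically irreducible subvariety. The residue field is
arbitrary, and the base may be any valuation ring, including a
ramified one of mixed characteristic. Thus the degeneration has a
rational point whenever the residue field is perfect and PAC. More
precisely, over every henselian field the geometric function field of
such a variety carries a Galois invariant valuation extending the
given one.
\end{abstract}

\maketitle

\section{Statement of results}

Ax asked whether every perfect PAC field is $C_1$,
\cite[Problem 3]{Ax}. Behind this lies a geometric question: does a
degeneration of a rationally connected variety contain a geometrically
irreducible subvariety defined over the residue field $k$? Positive
answers have been given in the following situations.
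\begin{enumerate}
\item[(i)] The field $k$ has characteristic $0$, \cite{Ko07},
\cite{HX}.
\item[(ii)] The field $k$ contains an algebraically closed field and
the generic fiber is separably rationally connected, \cite{St06},
extending \cite[Theorem 21.3.6(a)]{FJ}.
\item[(iii)] The base is the ring of integers of a local field and the
generic fiber is smooth and projective, \cite{EX}.
\end{enumerate}

We remove all restrictions on the residue field and on the base. A
variety over an algebraically closed field is called \emph{separably
rationally connected} if it is integral and its smooth locus contains
a very free rational curve. This includes the varieties of \cite{dJS}.

\begin{thm}\label{thm-pac}
Let $R$ be a valuation ring whose residue field $k$ is perfect and
PAC. Let $X$ be a proper $R$-scheme whose geometric generic fiber is
separably rationally connected. Then $X_k$ has a $k$-point.
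\end{thm}

\begin{rmk}
The case of hypersurfaces answers Ax's question affirmatively in every
characteristic.
\end{rmk}

The closest earlier results are those of Starr and of Hogadi and Xu.

\begin{thm}[\cite{St06}]
Let $X$ be proper and flat over a DVR, with separably rationally
connected geometric generic fiber in the sense of \cite{dJS}. If the
residue field $k$ contains an algebraically closed field, then $X_k$
contains a geometrically irreducible subvariety.
\end{thm}

In the later treatment \cite[\S 3]{St17} the DVR is taken to be
\emph{prime regular}. In mixed characteristic this restricts the
ramification. For example, it excludes $W(k)[\sqrt{up}\,]$ when the
residue of the unit $u$ is not a square in $k\ol{\FF}_p$.

\begin{thm}[{\cite[Theorem 1.2]{HX}}]\label{thm-HX}
Let $X\to B$ be a dominant proper morphism of varieties in
characteristic $0$, with $B$ klt and with rationally connected generic
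fiber. Then every fiber contains a geometrically irreducible,
rationally connected subvariety.
\end{thm}

Theorem \ref{thm-pac} follows from the next result, which holds over
all residue fields.

\begin{thm}\label{thm-irr}
Let $R$ be any valuation ring, with residue field $k$. Let $X$ be a
proper $R$-scheme whose geometric generic fiber is separably
rationally connected. Then $X_k$ contains a geometrically irreducible
closed subvariety.
\end{thm}

Two companion statements do not involve a model. Call a $K$-variety
$U$ \emph{SRC} if it is smooth and $U_{\ol K}$ is separably rationally
connected. It need not be proper.

\begin{thm}\label{thm-val}
Let $K$ be a henselian valued field and let $U$ be an SRC $K$-variety.
\begin{enumerate}
\item[(i)] The valuation of $\ol K$ has an extension to $\ol K(U)$
that is invariant under $\Aut(\ol K/K)$.
\item[(ii)] If the valuation is nontrivial, every finite extension of
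$K$ is unramified, and the residue field is PAC, then $U$ has a
$K$-point.
\end{enumerate}
\end{thm}

When $K$ has characteristic $0$, we reduce to Fano varieties as in
\cite{HX}, but we run the minimal model program on the generic fiber
only. The key step, Lemma \ref{lem-mean}, is a convexity property of
valuations. It is modelled on the geodesics of filtrations of Xu and
Zhuang, \cite{XZ}, and on Temkin's norm on differential forms,
\cite{Te}. We prove it with Wronskians rather than multiplier ideals,
so that the residue characteristic does not matter.

When $K$ has characteristic $p$, we combine the generic curves of
\cite{St06}, combs as in \cite{GHS} and \cite{dJS}, and Berkovich's
weight argument, \cite{Be00}. They show that the fixed locus of the
geometric Galois group in a skeleton is $\QQ$-acyclic, so Frobenius
has a fixed point there. For contractibility in residue characteristic
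$0$, see \cite{dFKX} and \cite{BF}.

In positive residue characteristic we do not prove that the subvariety
can be chosen rationally connected, as it can in Theorem
\ref{thm-HX}.

\section{Proofs}

Valuations have arbitrary rank. Absolute values and seminorms are real
and non-archimedean. For a valued field $K$ with residue field $k$, we
fix an extension of the valuation to $\ol K$ and write
$D\subset\Aut(\ol K/K)$ for its stabilizer.

\begin{defn}
An extension $k'/k$ is \emph{primary} if $k$ is separably closed in
$k'$. A valued field $K$ has \emph{property \textup{(P)}} if, for
every SRC $K$-variety $U$, the valuation extends to $K(U)$ with
primary residue extension.
\end{defn}

\begin{rmk}\label{rmk-P}
Suppose that a subgroup of $D$ surjects onto $\Gal(k^s/k)$ and fixes a
valuation of $\ol K(U)$ extending that of $\ol K$. This subgroup acts
trivially on the residue field of $K(U)$. That residue field is
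therefore primary over $k$.
\end{rmk}

\subsection*{Fraction fields of characteristic zero}

Let $K$ be a field of characteristic $0$ with a nontrivial absolute
value.

\begin{notat}
Let $V$ be a projective klt variety of dimension $n\geq1$ over $\ol K$
with $-K_V$ ample. Put $M=\ol K(V)$ and
$$
\mc M=\bigoplus_{m\in\ZZ}(\Omega^n_{M/\ol K})^{\otimes -m}
\ \supset\ \mc R=\bigoplus_{m\geq0}H^0(V,-mK_V).
$$
The algebra $\mc R$ is finitely generated, and $\mc M$ is its
localization at the nonzero homogeneous elements. A \emph{log form} is
a nonzero element
$$
\omega=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}
\in\mc M_{-1},\qquad f_i\in M^\times .
$$
Let $\mc P$ be the set of multiplicative seminorms $x$ on $\mc M$ that
extend the absolute value of $\ol K$ and satisfy $|\omega|_x\leq1$ for
every log form. Give it the topology of pointwise convergence.

For $r\geq1$ put $N=\binom{n+r}{n}$ and $e=Nr/(n+1)$. On a smooth
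variety, the bundle of $r$-jets of a line bundle $L$ has determinant
$L^N\otimes(\Omega^n)^e$. Exterior product of jets therefore defines a
$\ol K$-multilinear \emph{Wronskian}
$W_r:(\mc M_m)^N\to\mc M_{mN-e}$. For any transcendence basis $\xi$ of
$M$, any $g_i\in M$ and any $s\in\mc M_m$,
$$
W_r(g_1s,\dots,g_Ns)=
\det\bigl(\partial_\xi^\alpha g_i/\alpha!\bigr)_{|\alpha|\leq r,\,i}
\ s^N(d\xi_1\wedge\dots\wedge d\xi_n)^e .
$$
Since $V$ is normal, $W_r$ takes elements of $\mc R_m$ into $\mc R$.
For a log form $\omega$ as above, taking $\xi=f$ gives
\begin{equation}\label{eq-W}
W_r\bigl((sf^\alpha)_{|\alpha|\leq r}\bigr)
=\pm\,\omega^e\prod_{|\alpha|\leq r}sf^\alpha .
\end{equation}
\end{notat}

\begin{lem}\label{lem-klt}
The ring $\mc M$ is integral over the subring generated by $\mc R$ and
the log forms. A closed subset of $\mc P$ on which a finite set of
generators of $\mc R$ is bounded is compact. Finally, $\mc P$ is not
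empty.
\end{lem}

\begin{proof}
Let $\nu$ be a valuation of the fraction field of $\mc M$ that is
nonnegative on $\mc R$ and on all log forms. Let $0\neq h\in\mc M_d$.
For the first assertion it suffices to show that $\nu(h)=0$.

Take a log resolution of $V$ and the divisor of $h$, and a closed
point in the closure of the center of $\nu|_M$. Let
$\xi_1,\dots,\xi_n$ be local parameters there, adapted to the normal
crossings divisor, and let $\omega$ be their log form. Let
$s\in\mc R_m$, $m>0$, generate the line bundle $\mc O(-mK_V)$ at the
image point. Then
$$
s\,\omega^m\prod_i\xi_i^{m(1+a_i)}
$$
is a local unit, where $a_i>-1$ is the discrepancy of $\{\xi_i=0\}$.
Every factor has nonnegative value, so $\nu(\omega)=\nu(\xi_i)=0$.
Since $h\omega^d$ is a unit times a Laurent monomial in $\xi$, we get
$\nu(h)=0$.

On a subset as in the second assertion, every element of $\mc M$ is
now bounded. Compactness follows from Tychonoff's theorem.

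For the last assertion, extend the Gauss absolute value of
$\ol K(\xi)$ to $M$. The derivations $\partial/\partial\xi_i$ are
bounded on the completion of $\ol K(\xi)$, hence on its finite
extensions. Thus $|\omega/d\xi|$ is bounded over all log forms, where
$d\xi=d\xi_1\wedge\dots\wedge d\xi_n$. Extend the absolute value to
$\mc M=M[d\xi^{\pm1}]$ by giving $d\xi$ a small value.
\end{proof}

\begin{lem}\label{lem-wr}
For $x\in\mc P$ and $s_1,\dots,s_N\in\mc M_m$, we have
$|W_r(s_1,\dots,s_N)|_x\leq\prod_i|s_i|_x$.
\end{lem}

\begin{proof}
Let $O_0\subset O$ be the valuation rings of $\ol K\subset M$. As
$|\ol K^\times|$ is dense, it suffices to prove
$|W_r(g_1,\dots,g_N)|_x\leq1$ for $g_i\in O$.

Let $I$ be the kernel of $O\otimes_{O_0}O\to O$. Because $\ol K$ is
algebraically closed, $\Omega_{O/O_0}=I/I^2$ is torsion-free,
\cite[Theorem 6.5.20]{GR}. So it is flat, and so are its symmetric
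powers. The surjection $\Sym^j\Omega_{O/O_0}\to I^j/I^{j+1}$ is
bijective after tensoring with $M$, hence it is bijective. Thus
$(O\otimes O)/I^{r+1}$ embeds in the space of $r$-jets of $M$, and the
induced filtration has graded pieces $\Sym^j\Omega_{O/O_0}$.

The jets of the $g_i$ generate a free submodule. Its graded pieces are
finitely generated. They therefore lie in the symmetric powers of a
submodule of $\Omega_{O/O_0}$ with a basis $df_1,\dots,df_n$, where
$f_i\in O$. Taking determinants,
$W_r(g_1,\dots,g_N)\in O\cdot(df_1\wedge\dots\wedge df_n)^e$. The form
$df_1\wedge\dots\wedge df_n$ is $f_1\cdots f_n$ times a log form, so
its value is at most $1$.
\end{proof}

\begin{lem}\label{lem-izumi}
For $x_1,x_2\in\mc P$ there is a constant $\lambda>0$ such that
$|s|_{x_1}\leq\lambda^m|s|_{x_2}$ for all $m$ and all $s\in\mc R_m$.
\end{lem}

\begin{proof}
Embed $(M,x_1)$ and $(M,x_2)$ isometrically over $\ol K$ in a complete
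algebraically closed field $\Omega$. This gives points
$p_1,p_2\in V(\Omega)$, which we may assume distinct. The bound on log
forms shows that each $\partial/\partial\xi_i$ is bounded on
$(M,x_2)$. Also $|\alpha!|^{-1}$ grows at most exponentially. Hence
the Taylor series at $p_2$ of all $f\in M$ converge on one polydisc,
and $|f|\leq|f|_{x_2}$ on this neighborhood of $p_2$.

Let $\Gamma$ be the normalization of an integral curve in $V_\Omega$
through $p_1$ and $p_2$, and lift both points. Fix
$0\neq\theta\in\mc M_1$. There is an effective divisor $\Xi$ on
$\Gamma$, missing $p_1$ and $p_2$, such that $f=s/\theta^m$ has poles
bounded by $m\Xi$ for all $s\in\mc R_m$. By Riemann--Roch there is a
nonconstant function $\phi$, regular away from $p_2$, that vanishes on
$\Xi$ and not at $p_1$. Then $\phi^mf$ is regular away from $p_2$.

Choose $\rho\in|\Omega^\times|$ so large that $\rho\geq|\phi(p_1)|$
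and $\{|\phi|=\rho\}$ maps into the polydisc. The maximum principle on
$\{|\phi|\leq\rho\}$ gives
$|\phi(p_1)|^m|f|_{x_1}\leq\rho^m|f|_{x_2}$.
\end{proof}

\begin{lem}\label{lem-mean}
For $x_1,x_2\in\mc P$ there is $x\in\mc P$ such that
$|s|_x^2\leq|s|_{x_1}|s|_{x_2}$ for every homogeneous $s\in\mc R$.
\end{lem}

\begin{proof}
For $s\in\mc R_m$ put
$$
c(s)=\inf\Bigl\{\max_j\,(|s_j|_{x_1}|s_j|_{x_2})^{1/2}\ :\
s=\sum_j s_j,\ s_j\in\mc R_m\Bigr\}.
$$
Extend $c$ to $\mc R$ by taking the maximum over homogeneous
components. It is a submultiplicative norm, since
$c(s)\geq\lambda^{-m/2}|s|_{x_1}$ by Lemma \ref{lem-izumi}. By Lemma
\ref{lem-wr} and multilinearity,
\begin{equation}\label{eq-c}
c(W_r(s_1,\dots,s_N))\leq c(s_1)\cdots c(s_N).
\end{equation}
Let $\mc S$ be the compact space of multiplicative seminorms on
$\mc R$ bounded by $c$. The spectral radius formula
\cite[Theorem 1.3.1]{Be90} says that
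$\lim_j c(s^j)^{1/j}=\max_{x\in\mc S}|s|_x$. This number is positive
for nonzero homogeneous $s$.

Fix finitely many log forms. Choose nonzero homogeneous
$u_1,\dots,u_q\in\mc R$ such that these forms, and the functions $f_i$
defining them, are Laurent monomials in $u$. We claim that some
$x\in\mc S$ has all $|u_i|_x>0$ and has $|\omega|_x\leq1$ for each of
the chosen forms.

On the open positive orthant consider
$$
g(\beta)=\max_{x\in\mc S}\sum_i\beta_i\log|u_i|_x .
$$
This function is finite, convex and homogeneous. Choose a point
$\beta_0$ where it is differentiable, and choose $x$ attaining the
maximum at $\beta_0$. Then all $|u_i|_x$ are positive, and
$(\log|u_i|_x)_i$ is the gradient of $g$ at $\beta_0$.

For integer vectors $\beta$ with $\beta/l$ in a fixed compact subset
of the orthant, we have uniformly
\begin{equation}\label{eq-fek}
\log c(u^\beta)\leq g(\beta)+o(l)\qquad(l\to\infty).
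\end{equation}
Indeed, let $\delta>0$. Every rational ray in the orthant contains an
integer vector $b$ with $\log c(u^b)\leq g(b)+\delta|b|$. Finitely
many of these suffice to write each $\beta$, for large $l$, as a
multiple of one $b$ plus a nonnegative vector of length at most
$\delta l$. Now use that $c$ is submultiplicative and $g$ is locally
Lipschitz.

Let $\omega$ be one of the chosen forms, defined by $f_1,\dots,f_n$.
For small $\epsilon>0$ and large $l$ put $r=\lfloor\epsilon l\rfloor$
and $s_\alpha=u^{\lfloor l\beta_0\rfloor}f^\alpha$ for
$|\alpha|\leq r$. The $s_\alpha$ all have the same degree. They are
monomials in $u$ whose exponents are within $O(\epsilon l)$ of
$l\beta_0$, so they lie in $\mc R$. By \eqref{eq-fek} and
differentiability,
$$
\log c(s_\alpha)-\log|s_\alpha|_x\leq l\,\eta(\epsilon)+o(l),
\qquad\text{where }\eta(\epsilon)/\epsilon\to0
\text{ as }\epsilon\to0 .
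$$
By \eqref{eq-W} and \eqref{eq-c},
$|\omega|_x^e\leq\prod_\alpha c(s_\alpha)/|s_\alpha|_x$. Take
logarithms, divide by $Nl$, and let $l\to\infty$. Since $e/N=r/(n+1)$,
this gives $\epsilon\log|\omega|_x\leq(n+1)\eta(\epsilon)$. Letting
$\epsilon\to0$ proves the claim.

Now let the finite sets of forms and of elements $u_i$ increase. The
resulting seminorms are eventually defined on any given element of
$\mc M$. They are eventually bounded on it, by the integrality in
Lemma \ref{lem-klt}. Their limit along a cofinal ultrafilter lies in
$\mc P$ and is bounded by $c$ on $\mc R$.
\end{proof}

\begin{prop}\label{prop-0}
For every SRC $K$-variety $U$, the absolute value of $\ol K$ has a
$D$-invariant extension to $\ol K(U)$. In particular $K$ has property
\textup{(P)}.
\end{prop}

\begin{proof}
First consider a klt Fano variety $V$ defined over $K$. Then $D$ acts
on $\mc P$, and it acts on $\mc R$ with finite orbits. Let $T_0$ be a
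finite $D$-stable set of homogeneous generators of $\mc R$, and put
$\Phi_0(x)=\sum_{s\in T_0}|s|_x$. Fix $x_0\in\mc P$. By Lemma
\ref{lem-klt}, the set $\mc P_0=\{\Phi_0\leq\Phi_0(x_0)+1\}$ is
compact.

Let $T$ be any finite $D$-stable set of homogeneous elements of
$\mc R$. For small $\epsilon>0$, the function
$\Phi_0(x)+\epsilon\sum_{s\in T}|s|_x$ attains its minimum over
$\mc P$ at some $x\in\mc P_0$. It also attains it at $\gamma x$, for
each $\gamma\in D$. Apply Lemma \ref{lem-mean} to $x$ and $\gamma x$.
The inequality of arithmetic and geometric means forces
$|s|_x=|s|_{\gamma x}$ for all $s\in T$. By compactness some
$x\in\mc P_0$ satisfies this for all $T$ at once. Its restriction to
$M$ is $D$-invariant.

In general we use induction on $\dim U$, the case of a point being
trivial. By resolution and \cite[Corollary 1.3.3]{BCHM}, applied over
$K$ as in \cite{HX}, $U$ is birational to a Mori fiber space. Its base
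$B$ is rationally connected of smaller dimension, and its generic
fiber is a klt Fano variety over $K(B)$. By induction $\ol K(B)$ has a
$D$-invariant absolute value. Extend it to $\ol{K(B)}$. By invariance,
its stabilizer over $K(B)$ surjects onto $D$. Apply the Fano case over
$K(B)$ and restrict to $\ol K(U)$.
\end{proof}

\subsection*{Fraction fields of characteristic $p$}

Let $K$ be a finitely generated extension of $\FF_p((t))$, with an
absolute value extending the $t$-adic one. Assume that $t$ is a
uniformizer of $K$ and that
$\operatorname{trdeg}(k/\FF_p)=\operatorname{trdeg}(K/\FF_p((t)))$.
Let $\kappa\subset\ol K$ be the algebraic closure of $\FF_p((t))$.

Let $U$ be an SRC $K$-variety. We replace $U$ by the open set swept
out by very free curves. Then every finite set of geometric points
lies on a very free curve in $U$, \cite[IV.3.9]{Ko96}.

\begin{notat}
For a field $M\supset\kappa$, let $\Val(M)$ be the space of absolute
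values extending that of $\kappa$. For $\Sigma\subset\Val(M)$ and an
$M$-scheme $Y$ of finite type, let $Y_\Sigma$ be the space of points
of $Y$ together with an absolute value on the residue field lying over
$\Sigma$. With the Berkovich topology, it is compact if $\Sigma$ is
compact and $Y$ is projective. Unless coefficients are shown, $H^*$ is
\v{C}ech cohomology with coefficients in $\QQ$. It takes cofiltered
limits of compact spaces to colimits.

A tuple $w$ of nonzero elements is \emph{monomial} over a subfield $E$
if $|\sum a_\alpha w^\alpha|=\max|a_\alpha w^\alpha|$ for
$a_\alpha\in E$. It is \emph{Gauss} if moreover all $|w_i|=1$. Both
conditions persist over algebraic extensions of $E$. We use two
standard facts.
\begin{enumerate}
\item[(a)] Let $M'/M$ be algebraic. The preimage
$\Sigma'\subset\Val(M')$ of a compact set $\Sigma$ is compact, and
$H^*(\Sigma)\to H^*(\Sigma')$ is injective. If $M'/M$ is finite, then
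$\Val(M')\to\Val(M)$ is open.
\item[(b)] Let $M_1,M_2$ be valued extensions of an algebraically
closed field $E$, with $M_1$ algebraic over $E(w)$ and $w$ monomial
over $E$. Then $M_1\otimes_EM_2$ has exactly one absolute value that
extends the given ones and makes $w$ monomial over $M_2$.
\end{enumerate}
Fact (a) reduces to finite normal extensions, where the map is a
quotient by a finite group. In (b), the tensor norm is multiplicative
by \cite[\S 3]{Po}, and it dominates every other solution. Distinct
extensions of an absolute value of $M_2(w)$ to an algebraic extension
are incomparable.
\end{notat}

\begin{lem}\label{lem-skel}
There are a projective $K$-variety $X$ birational to $U$, a $D$-stable
compact polyhedron $\Delta\subset X^\an_{\ol K}$, and a
$D$-equivariant continuous retraction $X^\an_{\ol K}\to\Delta$, with
the following properties. The group $D$ acts on $\Delta$ through a
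finite group of simplicial automorphisms. Some transcendence basis $w$
of $K(U)/K$ is monomial over $\ol K$ at every point of $\Delta$.
\end{lem}

\begin{proof}
By \cite[Theorem 5.9]{dJ97}, see also \cite[Lemma 9.2]{Be99}, a
projective model of $U$ has an alteration $X_1$ of the following kind.
It is a projective tower of generically smooth nodal curves over the
integers of a finite extension of $K$. A finite group $G$ acts on it,
and the function field of $X_2=(X_1)_K/G$ is purely inseparable over
$K(U)$. The sheaf $\mc O_{X_2}\cap K(U)$ defines a projective model
$X$ and a finite universal homeomorphism $X_2\to X$.

By \cite[\S 8]{Be99}, $(X_1)^\an_{\ol K}$ retracts canonically onto a
skeleton, which realizes a finite polysimplicial set. Let $\Delta$ be
its quotient by $G$. \'Etale locally each curve in the tower has an
equation $xy=a$, and on the skeleton $x$ is monomial over the previous
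stage. Hence there are finitely many transcendence bases $\varphi$ of
a finite extension of $\ol K(U)$ such that every point of $\Delta$ has
an extension making some $\varphi$ monomial.

Put $n=\dim U$. Let $f_1,\dots,f_r$ be the nonzero coefficients of the
minimal polynomials over $K(U)$ of all the $\varphi_i$. By \cite{BG},
the vectors $(\log|f_j|)_j$ lie in finitely many $n$-dimensional
affine subspaces, defined by equations with integer coefficients and
constants in $\log|\ol K^\times|$. Choose an integer $n\times r$
matrix that is injective on each of them. Let $w$ be the corresponding
tuple of Laurent monomials in $f$.

Suppose that the $|\varphi_i|$ are multiplicatively independent modulo
$|\ol K^\times|$. By Newton polygons the $|f_j|$ have rank $n$ modulo
$|\ol K^\times|$. Then so do the $|w_i|$, and $w$ is monomial. Such
absolute values are dense among those making $\varphi$ monomial, by
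(a) and because $|\ol K^\times|$ is countable. Being monomial is a
closed condition.
\end{proof}

Let $H\subset D$ be the normal subgroup acting trivially on $\kappa$,
and put $F=\Delta^H$. From here through Proposition \ref{prop-acyc} we
replace $K$ by $K\kappa$, so that $D=H$. Note that $K/\kappa$ has a
Gauss transcendence basis.

Call a valued extension $L/K$ \emph{inert} if only one multiplicative
seminorm on $L\otimes_KK^s$ extends the given absolute values.
Subextensions and completions of inert extensions are inert. If $L$ is
inert, a point of $X(L)$ has a unique lift to $X^\an_{\ol K}$. This
lift is fixed by $D$, so it retracts to a point of $F$. By
compactness, that point depends continuously on the image in $X^\an$.

\begin{lem}\label{lem-line}
Let $M/K$ be finitely generated, regular and inert. Let $w$ be a
separating transcendence basis of $M/\kappa$ that is monomial over
$\kappa$. Adjoin Gauss variables $z,b_i$ to $M$ and put
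$$
M_1=M(z,b),\qquad a_i=w_i/(z-b_i),\qquad E=\kappa(a,b).
$$
Then $M_1/E$ is regular, $M_1/E(z)$ is finite separable, and $z$ is
Gauss over $E$. For every valued extension $\Omega/E$, the field
$\Omega M_1=\operatorname{Frac}(\Omega\otimes_EM_1)$ has exactly one
absolute value extending the given ones and making $z$ Gauss over
$\Omega$. With it, $\Omega M_1$ is inert.
\end{lem}

\begin{proof}
Put $\MM=M\otimes_KK^s$ and $\MM_1=\MM(z,b)$, with their unique
absolute values. Mark a second copy of $\MM_1$ over $E$ with primes,
so $w_i'=a_i(z'-b_i)$. Then
$$
E(z)=\kappa(w,z,b),\qquad E(z,z')=\kappa(w,w',z,z').
$$
Both birational changes of variables are defined over $\FF_p$ and are
homogeneous for $|a_i|=|w_i|$, $|b_i|=|z|=|z'|=1$. So they preserve
monomial tuples, these being the tuples that are algebraically
independent in the graded residue field. In particular $z$ is Gauss
over $E$.

The ring $\MM_1\otimes_E\MM_1'$ embeds in a localization of the domain
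$(\MM\otimes_\kappa\MM')[z,z']$, and has the same fraction field $L$.
So $E$ is algebraically closed in $\MM_1$. Also $\MM_1$ is separable
over $E(z)$. This proves the first assertions.

For the rest it suffices to show that $\Omega\MM_1$ has exactly one
absolute value of the required kind. We may take $\Omega$
algebraically closed, and then by (b) we may take $\Omega=\ol E$.
Existence is clear. Let $v_1,v_2$ be two solutions, and form
$v_1\otimes v_1$ and $v_1\otimes v_2$ over $\ol E$ using (b). For both
of them $(w,w',z,z')$ is monomial over $\kappa$. By (b) over $\kappa$,
they agree on $L$. Hence some $\gamma\in\Aut(\ol E/E)$ carries the
first to the second. Then $\gamma v_1=v_1$ and $\gamma v_1=v_2$.
\end{proof}

A transcendence basis that is monomial on a compact subset of
$\Val(M)$ can always be made separating. Add to it $\epsilon$ times a
separating basis, for small general $\epsilon\in\kappa$.

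Call an $\Af^N$-scheme an \emph{$h$-slice} if, up to nilpotents, it is
the zero locus of $h$ functions on an affine \'etale $\Af^N$-scheme.

\begin{lem}\label{lem-comb}
Let $C$ be a smooth projective connected curve over an algebraically
closed field $\Omega$, with $K\subset\Omega(C)$. Let $C'\to C$ be
finite and generically \'etale, with $C'$ a reduced curve. Let $s$ be
a $K$-morphism from its generic fiber to an affine open subset of $U$.
There are an integer $h$ and a dense open $C^\circ\subset C$ such that
the following holds over every algebraically closed extension of
$\Omega$.

Let $Z\to\Af^N$ be flat and projective, with a morphism $Z\to C$.
Suppose $Z_0$ is obtained from $C'$ by attaching, for finitely many
$c\in C^\circ$, a copy of $\PP^1$ that is contracted to $c$ and meets
$C'$ in a node at each point over $c$. Then there are an $h$-slice
$S$, a point $P\in S$ over $0$, and a $K$-morphism to $U$ from the
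generic fiber of $Z_S\to C$ that equals $s$ over $P$.
\end{lem}

\begin{proof}
There is a separated model $\mc U\to C$ of $U_{\Omega(C)}$, of finite
type, such that $s$ extends to $C'$. To obtain it, first spread out
over a dense open $C^\circ$. Near each remaining point, rescale an
affine embedding of the given open subset until the coordinates of $s$
are regular on $C'$, and take the closure. Put
$$
h=\dim\operatorname{Ext}^1(Ls^*\mathbb L_{\mc U/C},\mc O_{C'})<\infty.
$$
Shrink $C^\circ$ so that $\mc U$ is smooth over it, and so that the
values of $s$ over each $c\in C^\circ$ lie on a very free curve in
$\mc U_c$.

Compose these curves with interpolating self-maps of $\PP^1$ of large
degree. This extends $s$ to $\phi:Z_0\to\mc U$ with
$H^1(\PP^1,\phi^*T_{\mc U/C}(-\text{nodes}))=0$ on each attached
curve. Hence the obstruction space
$\operatorname{Ext}^1(L\phi^*\mathbb L_{\mc U/C},\mc O_{Z_0})$ of
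\cite[III.2.2.4]{Il} has dimension at most $h$.

The $C$-morphisms from fibers of $Z$ to $\mc U$ form an algebraic
space locally of finite type over $\Af^N$, \cite[\S 6]{Ar}. By
obstruction theory, \'etale locally at $\phi$ it is cut out by $h$
equations in an \'etale neighborhood of the origin of
$\Af^N\times\Af^d$, for some $d$. Set the last $d$ coordinates equal
to $0$.
\end{proof}

Write $A_1,\dots,A_N$ for the coordinates on $\Af^N\subset\PP^N$. Put
$|A|=\max_i|A_i|$, and $|A|=\infty$ at infinity.

\begin{lem}\label{lem-lef}
Let $B\supset\kappa$ be a field and let $\Sigma\subset\Val(B)$ be
compact. Let $Y$ be a projective $B$-scheme with a morphism
$\pi:Y\to\PP^N$. Let $P\in Y(B)$ have an open neighborhood $S$ that is
an $h$-slice. If $m<N-h$ and $\beta\in H^m(Y_\Sigma)$ vanishes on
$\{|A|\geq1\}$, then $P^*\beta=0$ in $H^m(\Sigma)$.
\end{lem}

\begin{proof}
Adjoin Gauss variables $u_i$ to $B$; this does not change the space
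$\Sigma$. Let $\Lambda$ be the generic hyperplane $\sum u_iA_i=1$. Put
$Y'=\pi^{-1}\Lambda$ and $S'=S\cap Y'$. Then $\beta$ vanishes on
$Y'_\Sigma$.

Fix a prime $\ell\neq p$. Over $\ol B$ we have
\begin{equation}\label{eq-wl}
H^j_\et(S,S';\ZZ/\ell)=0\quad\text{for }j<N-h .
\end{equation}
Indeed $(\ZZ/\ell)_S[N-h]$ lies in ${}^pD^{\geq0}$, because each
equation lowers the bound by at most one. So does its direct image
under the quasi-finite map $\pi|_S$. This direct image commutes with
restriction to the generic hyperplane, by smooth base change. Artin
vanishing for compactly supported cohomology on
$\PP^N\setminus\Lambda$ now gives \eqref{eq-wl}; see
\cite[2.2.5, \S 4.1]{BBD}.

By a limit argument we may assume that $B=\kappa(T)$ for a variety $T$
over which all these schemes and $P$ spread out. Shrink $T$ so that
the relative cohomology sheaves of $(S,S')\to T$ with coefficients
$\ZZ/\ell$ vanish in degrees $\leq m$. The same then holds for all
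$\ZZ/\ell^n$.

By properness, a nonzero multiple of $\beta$ extends to an integral
class on $Y^\an|_W$ that vanishes on $Y'^{\an}|_W$, for an open
neighborhood $W$ of $\Sigma$ in $T^\an$. Higher direct images commute
with analytification, \cite[\S 7.5]{Be93}. Hence
$$
H^m_\et(S^\an|_W,\ZZ/\ell^n)\to H^m_\et(S'^{\an}|_W,\ZZ/\ell^n)
$$
is injective. So a nonzero multiple of $P^*\beta$ comes from a class
in $H^m(W,\ZZ)$ that dies in $H^m_\et(W,\ZZ/\ell^n)$ for every $n$.

It remains to show that such a class vanishes in $H^m(\Sigma)$. Cover
$\Sigma$ by finitely many compact domains in $W$ given by inequalities
$|f_i|\leq1$ with $f_i\in B$. Apply \cite[Theorem 6.5]{dJ96} to a
projective model of $T$ on which the $f_i$ are morphisms to $\PP^1$.
We get a strictly semistable alteration over the integers of a finite
extension of $\FF_p((t))$. Its geometric special fiber has an open
subset $O$ whose tube $]O[$ maps into $W$ and contains the preimage of
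$\Sigma$. By (a), it suffices to prove that
$$
H^*(\,]O[\,,\QQ_\ell)\to H^*_\et(\,]O[\,,\QQ_\ell)
$$
is an isomorphism onto the part of Frobenius weight $0$.

We use induction on the number of strata of $O$, meaning connected
components of intersections of irreducible components. Two distinct
minimal strata are disjoint, and Mayer--Vietoris for their complements
gives the inductive step. If there is only one minimal stratum, then
the dual complex of $O$ is a simplex, and $]O[$ is contractible by
\cite[\S 5]{Be99}. The \'etale cohomology of $]O[$ is
$H^*(O,R\Psi\QQ_\ell)$, \cite{Be94}. The sheaf $R^b\Psi\QQ_\ell$ has a
resolution by sums of constant sheaves $\QQ_\ell(-b)$ on strata,
\cite{RZ}. The strata are smooth, so their groups $H^a(\QQ_\ell(-b))$
have weights at least $a+2b$ by Deligne's theorem. Only $a=b=0$
contributes to weight $0$, and it gives the cohomology of the simplex.
\end{proof}

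\begin{prop}\label{prop-acyc}
The polyhedron $F$ is nonempty and $\QQ$-acyclic.
\end{prop}

\begin{proof}
\emph{Step 1: $F$ is nonempty.} Apply Lemma \ref{lem-line} with $M=K$
and with $\Omega$ the completion of $\ol E$. Let $C$ be the curve over
$\Omega$ with function field $\Omega M_1$. The completion $L$ of this
field is inert. It suffices to find a point of $U(L)$, for then $U(L)$
is Zariski dense and $X(L)$ is not empty.

Choose a closed point of $U_{\Omega(C)}$ with separable residue field.
We may assume that its degree $n$ is at least $2$. A primitive element
presents it as the generic point of an integral curve
$C'=\{g=0\}\subset C\times\PP^1$, with
$g\in H^0(\mc L\boxtimes\mc O(n))$. Take $h$ and $C^\circ$ from Lemma
\ref{lem-comb}. Let $q$ be a binary form of degree $n$ over $\Omega$
with simple roots. Let $f$ be a section of a line bundle $\mc L'$ of
large degree, whose zeros are simple and lie in $C^\circ$. Apply the
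lemma to
$$
Z=\{fg+Aq=0\},\qquad A\in H^0(\mc L\otimes\mc L')=\Af^N .
$$
As $N>h$, the image of $S$ in $\Af^N$ has positive dimension, so its
$\Omega$-points are unbounded. For large $A$ in this image, $q+(f/A)g$
has a root over $L$ by Hensel's lemma. This root maps to a point of
$U(L)$.

\emph{Step 2: a family of double covers.} Fix $\alpha\in H^m(F)$. We
will prove that $\mathrm{pr}_0^*\alpha=\mathrm{pr}_1^*\alpha$ on
$F\times F$. Restricting to $F\times\{\text{point}\}$ then shows that
$F$ is acyclic.

Put $M=K(U\times U)$. By (b) and Lemma \ref{lem-skel}, each pair in
$F\times F$ determines a $D$-invariant absolute value on
$\ol K(U\times U)$. These form a compact set, by (a) and because being
monomial is a closed condition. Restricting them to $M$ gives a set
$\Sigma\cong F\times F$ of inert absolute values, with a common
monomial separating basis over $\kappa$. Form $M_1$ and $E$ as in
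Lemma \ref{lem-line}. Let $C$ be the curve over $\ol E$ with function
field $\ol EM_1$. The two projections are points $s_0,s_1\in U(M)$.
Take $h$ and $C^\circ$ from Lemma \ref{lem-comb} for $C'=C\sqcup C$
and $s=(s_0,s_1)$.

Choose $N>h+m$ and adjoin Gauss variables $c_1,\dots,c_{2N}$ to $M_1$.
Put $\Omega_0=\ol{E(c)}$ and $B=\Omega_0M_1$. Let
$\Sigma_B\subset\Val(B)$ be the preimage of the Gauss lift of
$\Sigma$. By (a), $H^m(\Sigma)$ injects into $H^m(\Sigma_B)$. At every
point of $\Sigma_B$, $z$ is Gauss over $\Omega_0$.

Put $f=\prod_j(z-c_j)$ and $A=\sum_{i=1}^NA_iz^{i-1}$, and consider
$$
Q=Ay^2+fy+Af .
$$
Regard $y$ as the fiber coordinate on $z^*\mc O(N)$. Then $Q=0$
defines a flat family $Z\to\Af^N$ of curves on
$\PP(\mc O\oplus z^*\mc O(N))$ over $\Omega_0$. The fiber $Z_0$
consists of the sections $y=0$ and $y=\infty$ and the fibers over the
zeros of $f$. These zeros are simple and lie in $C^\circ$, since $z$
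is separable and the $c_j$ are transcendental over $\ol E$. Lemma
\ref{lem-comb} gives an $h$-slice $S$ and a point $P$.

\emph{Step 3: a compactification.} The points $s_0,s_1$ are generic,
so they lie where $U$ and $X$ agree. Near $P$, the graph of the map on
the double cover is therefore a morphism $\psi$ from $S_B$ to the
projective scheme $\operatorname{Hilb}^2(\PP^1\times X_B)$. Write its
homogeneous coordinates near $P$ as $\sum_j g_{ij}\mu_j$, with
$g_{ij}\in\mc O(S)$ and with $\mu_j\in B$ linearly independent over
$\Omega_0$.

Give $S$ its reduced structure. Shrink it so that all its components
contain $P$ and the $g_{ij}$ have no common zero. Choose a reduced
projective compactification $Y$ of $S$ over $\Omega_0$ on which both
$S\to\PP^N$ and $[g_{ij}]$ extend to morphisms. By linear
independence, $\psi$ is defined at the generic point of every fiber of
$Y_B\to Y$. By density, wherever $\psi$ is defined over $\Af^N$, its
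cycle projects to the divisor of $Q$ on $\PP^1$.

A point of $(Y_B)_{\Sigma_B}$ determines a point of $\Sigma_B$ and a
point $\zeta\in Y$ with a compatible absolute value on
$\Omega_0(\zeta)$. Let $\mc Y$ be the closed subset where $z$ is Gauss
over $\Omega_0(\zeta)$. By (b), $\mc Y$ maps bijectively to the space
of such pairs, and by compactness homeomorphically. This gives a
continuous retraction $(Y_B)_{\Sigma_B}\to\mc Y$ that preserves $|A|$
and fixes the section $P$. A point of $\mc Y$ is generic in its fiber
over $Y$. Its field is $L=\Omega_0(\zeta)M_1$, which is inert by Lemma
\ref{lem-line}.

\emph{Step 4: the two branches merge.} Consider a point of $\mc Y$
with $|A|\leq1$. If $|A|<1$, then $Q$ has two roots over the
completion of $L$. Their absolute values are $|A|$ and $1/|A|$.

If $|A|=1$, we claim that the reduction of $Q$ is irreducible over the
residue field of $LK^s$. Let $\Omega$ be an algebraic closure of
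$\Omega_0(\zeta)$, and mark residues with a tilde. As $\deg A<\deg f$,
some $\tilde c_j$ is not a root of $\tilde A$. The polynomial
$\tilde Q$ over $\tilde\Omega(z)$ is separable, and it is Eisenstein
at $z=\tilde c_j$.

On the other hand, the Gauss valued field $\ol E(z)$ is defectless,
\cite[5.3.2]{BGR}. Comparing degrees at finite levels, the residue
field of $\Omega M_1K^s$ is therefore the compositum of $\tilde\Omega$
and the residue field of $\ol EM_1K^s$. Its separable subextensions
over $\tilde\Omega(z)$ are unramified at $\tilde c_j$, because
$\tilde c_j$ is transcendental over $\tilde E$. This proves the claim.
So when $|A|=1$ the double cover has a single point above the given
one. It is inert and has $|y|=1$.

Over $\mc Y_{\leq1}=\{|A|\leq1\}$ the roots of $Q$ are distinct, so
$\psi$ maps the double cover continuously to $X^\an$. All its points
are inert, so it maps continuously to $F$. Each of its compact subsets
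$\{|y|\leq1\}$ and $\{|y|\geq1\}$ projects bijectively to
$\mc Y_{\leq1}$. We obtain continuous maps
$$
e_0,e_1:\mc Y_{\leq1}\to F
$$
that agree where $|A|=1$. On the section $P$, the pair $(e_0,e_1)$ is
the projection $\Sigma_B\to F\times F$.

The class $\mathrm{pr}_0^*\alpha-\mathrm{pr}_1^*\alpha$ lifts to the
cohomology of $F\times F$ relative to the diagonal. Pull a lift back
by $(e_0,e_1)$, extend it by zero to $\mc Y$, and pull it back by the
retraction. The result is a class $\beta$ on $(Y_B)_{\Sigma_B}$ that
vanishes on $\{|A|\geq1\}$. By Lemma \ref{lem-lef}, $P^*\beta=0$. Thus
$\mathrm{pr}_0^*\alpha-\mathrm{pr}_1^*\alpha$ vanishes on $\Sigma_B$,
hence on $F\times F$.
\end{proof}

We now return to the original field $K$, in which $t$ is a
uniformizer.

\begin{prop}\label{prop-p}
The field $K$ has property \textup{(P)}.
\end{prop}

\begin{proof}
Because $t$ is a uniformizer and $\FF_p$ is perfect, the residue field
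of $K\kappa$ is $k\ol\FF_p$. So $H$ surjects onto
$\Gal(k^s/k\ol\FF_p)$. Choose $\sigma\in D$ inducing a topological
generator of $\Gal(k\ol\FF_p/k)$. It acts on the compact
$\QQ$-acyclic polyhedron $F=\Delta^H$. By the Lefschetz fixed point
theorem it fixes a point. The stabilizer of this point is an open
subgroup of $D$ containing $H$ and $\sigma$, so it surjects onto
$\Gal(k^s/k)$. Apply Remark \ref{rmk-P}.
\end{proof}

\subsection*{Arbitrary valuations}

Let $\mc T$ be the class of nontrivially valued henselian fields all
of whose finite extensions are unramified. These are the tame fields
with nonzero divisible value group, and their residue fields are
perfect. We use three consequences of \cite{Ku}.
\begin{enumerate}
\item[(T1)] Every nontrivially valued field has an algebraic extension
in $\mc T$ with purely inseparable residue extension. Indeed a maximal
algebraic extension with such residue extension lies in $\mc T$,
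\cite[Theorem 3.2]{Ku}.
\item[(T2)] Let $K\in\mc T$, and let $K'$ be a nontrivially valued,
relatively algebraically closed subfield with algebraic residue
extension. Then $K'\in\mc T$ and the residue fields are equal,
\cite[Lemma 3.7]{Ku}.
\item[(T3)] An inclusion of fields in $\mc T$ is existentially closed,
resp.\ elementary, if the inclusion of residue fields is so,
\cite[Theorem 1.4]{Ku}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm-val}]
We begin with (ii). Let $K_1\subset K$ be generated by lifts of a
transcendence basis of $k$ over its prime field and, in equal
characteristic, by a nonzero element of positive value. Then $K_1$ is
discretely valued. By (T2) and (T3), its relative algebraic closure is
an elementary subfield of $K$.

The variety $U$ is a fiber of a family of SRC varieties over a base of
finite type over $\ZZ$. The assertion that every fiber over a rational
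point has a rational point is first order. So we may assume that $K$
is algebraic over $K_1$.

Now $K$ is a directed union of finitely generated, discretely valued
fields $K_i$, each with property (P). In characteristic $0$ this is
Proposition \ref{prop-0}. In characteristic $p$ we may take the
residue transcendence degree of $K_i$ to be one less than its
transcendence degree. Then Proposition \ref{prop-p} applies to
$K_i\cdot\FF_p((t))\subset\widehat{K_i}$, where $t$ is a uniformizer
of $K_i$.

For large $i$ the variety $U$ is defined over $K_i$. Take the limit,
along a cofinal ultrafilter, of the valuations on $K_i(U)$ given by
(P). This is a valuation on $K(U)$. Its residue field is primary over
$k$, since a root of a separable irreducible polynomial would already
occur at some level $i$. By (T1), $K(U)$ embeds in a field of $\mc T$
whose residue field is regular over $k$. A PAC field is existentially
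closed in every regular extension. By (T3), $U$ has a $K$-point.

Next we show that every valued field $K$ has property (P). Choose a
perfect PAC field $k'$ that is primary over $k$, \cite[\S 13.4]{FJ}.
Choose a nontrivially valued extension of $K$ with residue field $k'$.
By (T1) we may take it to be a field $K'\in\mc T$. By (ii), $U(K')$ is
not empty, so it is Zariski dense because $K'$ is henselian. Hence
$K(U)$ embeds over $K$ in an ultrapower of $K'$. The residue field of
that ultrapower is primary over $k$.

For (i), let $L/K$ be finite Galois with group $G$. Let $G$ act on
$L'=L(x_g:g\in G)$ through its action on $L$ and by translating the
indices. The Gauss valuation is invariant, and $G$ acts faithfully on
its residue field. Put $K'=(L')^G$. The residue extension of $L'/K'$
is then Galois of degree $|G|$.

Take a valuation on $K'(U)$ given by (P). Since its residue field is
primary over that of $K'$, any extension to $L'(U)$ has residue degree
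$|G|$. So the extension is unique, and its restriction to $L(U)$ is
$G$-invariant. The extensions to $\ol K(U)$ of the valuation of
$\ol K$ form a compact space in the constructible topology. Invariance
on $L(U)$ is a closed condition. Letting $L$ increase proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-irr}]
Let $K$ be the fraction field of $R$ and let $U$ be the smooth locus
of $X_K$. We have just seen that $K$ has property (P). By properness,
the resulting valuation on $K(U)$ has a center $\xi\in X_k$. The
extension $k(\xi)/k$ is primary, so the closure of $\xi$ is
geometrically irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pac}]
As $k$ is perfect, the subvariety given by Theorem \ref{thm-irr} is
geometrically integral. As $k$ is PAC, it has a $k$-point.
\end{proof}

Finally, let $k$ be perfect and PAC, and consider a hypersurface of
degree at most $n$ in $\PP^n_k$. Lift its equation to a DVR of
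characteristic $0$ with residue field $k$, in such a way that the
generic fiber is smooth. That fiber is Fano, hence separably
rationally connected, \cite[V.2.13, IV.3.10]{Ko96}. By Theorem
\ref{thm-pac} the hypersurface has a $k$-point, so $k$ is $C_1$.

\begin{thebibliography}{BCHM}

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraization of formal moduli I},
Global Analysis, Univ. Tokyo Press, 1969.

\bibitem[Ax]{Ax} J. Ax, \emph{The elementary theory of finite fields},
Ann. of Math. 88 (1968).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne,
\emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Be90]{Be90} V. Berkovich, \emph{Spectral theory and analytic
geometry over non-Archimedean fields}, AMS, 1990.

\bibitem[Be93]{Be93} V. Berkovich, \emph{\'Etale cohomology for
non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[Be94]{Be94} V. Berkovich, \emph{Vanishing cycles for formal
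schemes}, Invent. Math. 115 (1994).

\bibitem[Be99]{Be99} V. Berkovich, \emph{Smooth $p$-adic analytic
spaces are locally contractible}, Invent. Math. 137 (1999).

\bibitem[Be00]{Be00} V. Berkovich, \emph{An analog of Tate's
conjecture over local and finitely generated fields}, IMRN (2000).

\bibitem[BG]{BG} R. Bieri and J. Groves, \emph{The geometry of the set
of characters induced by valuations}, J. Reine Angew. Math. 347
(1984).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010).

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert,
\emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[BF]{BF} M. Brown and T. Foster, \emph{Rational connectivity
and analytic contractibility}, arXiv:1406.7312.

\bibitem[dFKX]{dFKX} T. de Fernex, J. Koll\'ar and C. Xu, \emph{The
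dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability
and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[dJ97]{dJ97} A. J. de Jong, \emph{Families of curves and
alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[dJS]{dJS} A. J. de Jong and J. Starr, \emph{Every rationally
connected variety over the function field of a curve has a rational
point}, Amer. J. Math. 125 (2003).

\bibitem[EX]{EX} H. Esnault and C. Xu, \emph{Congruence for rational
points over finite fields and coniveau over local fields}, Trans.
Amer. Math. Soc. 361 (2009).

\bibitem[FJ]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, 2nd
ed., Springer, 2005.

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory},
Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families
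of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[HX]{HX} A. Hogadi and C. Xu, \emph{Degenerations of
rationally connected varieties}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[Il]{Il} L. Illusie, \emph{Complexe cotangent et
d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic
varieties}, Springer, 1996.

\bibitem[Ko07]{Ko07} J. Koll\'ar, \emph{A conjecture of Ax and
degenerations of Fano varieties}, Israel J. Math. 162 (2007).

\bibitem[Ku]{Ku} F.-V. Kuhlmann, \emph{The algebra and model theory of
tame valued fields}, J. Reine Angew. Math. 719 (2016).

\bibitem[Po]{Po} J. Poineau, \emph{Les espaces de Berkovich sont
ang\'eliques}, Bull. Soc. Math. France 141 (2013).

\bibitem[RZ]{RZ} M. Rapoport and T. Zink, \emph{\"Uber die lokale
Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982).

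\bibitem[St06]{St06} J. Starr, \emph{Degenerations of rationally
connected varieties and PAC fields}, arXiv preprint, February 2006.

\bibitem[St17]{St17} J. Starr, \emph{Rationally simply connected
varieties and pseudo algebraically closed fields}, arXiv:1704.02932.

\bibitem[Te]{Te} M. Temkin, \emph{Metrization of differential
pluriforms on Berkovich analytic spaces}, Nonarchimedean and Tropical
Geometry, Springer, 2016.

\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, \emph{Uniqueness of the
minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\end{thebibliography}

\end{document}
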